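\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bM}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[a.s. scattering for the 3D energy-critical NLW]{Almost sure scattering for the 3D energy-critical defocusing nonlinear wave equation with rough Gaussian data}
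\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing quintic wave equation on $\bR^3$ and on three-dimensional tori is almost surely globally well-posed for large Gaussian data of power-law type and regularity $s>\frac{2}{17}$. For spatially localized data on $\bR^3$ the solutions almost surely scatter. No symmetry is assumed. The proof combines a deterministic bound on the metric entropy of the set of possible nonlinear components with Gaussian concentration, and it uses neither a Morawetz estimate for the forced equation nor an invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing quintic wave equation in three space dimensions,
\begin{equation}\label{equ:ivp}
\left\{\begin{aligned}
-\partial_t^2u+\Delta u&=u^5\ \text{ on }\bR\times\bR^3,\\
(u,\partial_tu)|_{t=0}&=(f_0,f_1),
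\end{aligned}\right.
\end{equation}
with large random initial data far below the energy space. We show that Gaussian data of power-law type and regularity $s>\frac2{17}$ almost surely give rise to global solutions, and that these solutions scatter when the data are localized in space.

\medskip

The rescaling $u(t,x)\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ preserves both the equation and its conserved energy
\[
\int_{\bR^3}\frac12|\nabla_{t,x}u|^2+\frac16u^6\,dx,
\]
so the problem is energy-critical. Finite energy solutions are global and scatter, with space-time bounds that depend only on the energy; see Struwe \cite{Struwe}, Grillakis \cite{Grillakis}, Shatah-Struwe \cite{ShSt} and Bahouri-G\'erard \cite{BG}. Below the energy space the problem is ill-posed \cite{CCT}. Since the work of Bourgain \cite{B96} and Burq-Tzvetkov \cite{BT1,BT4} one expects that random data nevertheless behave like smooth data, including for long times.

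\medskip

For energy-critical wave equations, almost sure global existence was proved by Pocovnicu \cite{Poc} for $s>0$ in dimension four and $s\geq0$ in dimension five. Dodson, L\"uhrmann and Mendelson \cite{DLM} obtained the first almost sure scattering theorem, for randomizations of radial data on $\bR^4$. Non-radial data on $\bR^4$ were then treated, with other randomizations, by Bringmann \cite{Br4} and Spitz \cite{Spitz}.

Three dimensions are harder, because the quintic nonlinearity makes the basic energy inequality superlinear. Oh and Pocovnicu \cite{OP,OP2} proved almost sure global existence on $\bR^3$ and on the torus for $s>\frac12$; see \cite{LM,SX} for lower powers. Bringmann \cite{Br3} proved almost sure scattering for \eqref{equ:ivp} under a randomization that keeps the data radial, and de Suzzoni \cite{dS} used the Penrose transform to obtain scattering for energy-subcritical powers. We know of no published large data result for non-radial random data that gives global existence for \eqref{equ:ivp} below $s=\frac12$, or scattering below $s=1$. Theorem~\ref{thm:main} gives both.

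\subsection{Randomization procedure}

We write $\cH^r=H^r\times H^{r-1}$ and $u[t]=(u(t),\partial_tu(t))$. Let $0<s<1$, let $g_n$ be independent standard real Gaussians, and let $\mathbf e_n$ be pairs of real-valued functions. On a compact three-manifold we call
\[
f^\omega=(f_0^\omega,f_1^\omega)=\sum_ng_n(\omega)\,\mathbf e_n
\]
\emph{Gaussian data of order $s$} if
\begin{equation}\label{equ:CM}
\Bigl\|\sum_nc_n\mathbf e_n\Bigr\|_{\cH^{s+3/2}}\lesssim\|c\|_{\ell^2}.
\end{equation}
The series then converges almost surely in $\cH^r$ for every $r<s$. On $\bR^3$ we use the same name if \eqref{equ:CM} holds for $\chi\mathbf e_n$ whenever $\chi\in C_c^\infty(\bR^3)$. We call the data \emph{localized} if \eqref{equ:CM} holds for $\langle x\rangle^8\mathbf e_n$.

On a torus the basic examples are the fractional Gaussian fields, for which the $k$-th Fourier coefficient of $f_j^\omega$ has standard deviation $\langle k\rangle^{j-s-3/2}$. On $\bR^3$, let $(f_0^\omega,f_1^\omega)$ be the unit-scale randomization of $(f_0,f_1)$ used in \cite{LM,DLM}, in which the pieces $\psi(D-k)f_j$, $k\in\bZ^3$, of a smooth partition of frequency space receive independent Gaussian coefficients. By almost orthogonality, these data are localized and of order $s$ if
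\[
|\partial^\alpha\hat f_j(\xi)|\lesssim\langle\xi\rangle^{j-s-3/2},\qquad|\alpha|\leq8,\quad j=0,1.
\]
For $\hat f_j=\langle\xi\rangle^{j-s-3/2}$, and for the fractional fields, almost surely $f^\omega\notin\cH^s$.

\subsection{Statement of main results and strategy of proof}

Finite speed of propagation and the Penrose transform reduce \eqref{equ:ivp} to the equation
\begin{equation}\label{equ:compact}
\cL u+au^5=0\ \text{ on }[0,T_0]\times\bM,\qquad\cL=\partial_t^2-\Delta+\kappa,
\end{equation}
in one of two settings:
\begin{itemize}
\item[(T)] $\bM=\bR^3/\lambda\bZ^3$, $\kappa=0$, $a=1$, and $\lambda,T_0\geq1$ are arbitrary;
\item[(S)] $\bM=\bS^3$, $\kappa=1$, $T_0=\pi$, and $a=\Omega_+^2$, where $\Omega=\cos t+\cos\theta$ and $\theta$ is the distance to the north pole.
\end{itemize}
We denote the free evolution by $S(t)$. A solution on $[0,T]$ is a function $u\in L^5_tL^{10}_x$ with $u[0]\in\cH^0$ that satisfies Duhamel's formula. If $S(t)f$ is bounded on $[0,T_0]\times\bM$, the standard local theory gives a unique solution with data $f$ on a maximal interval $I_*\subset[0,T_0]$. Either $I_*=[0,T_0]$, or the $L^5_tL^{10}_x$ norm on $I_*$ is infinite.

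As in \cite{Poc,DLM}, the first step is a reduction to an energy bound. Here it is important that the rough part of the solution may be chosen anew at each time.

\begin{theorem}\label{thm:conditional}
Let $u$ be a maximal solution as above. Suppose there is $E<\infty$ such that for every $t\in I_*$ one can write $u[t]=\phi+\psi$ with
\[
\|\psi\|_{\cH^1}^2\leq2E,\qquad|S(t'-t)\phi|\leq1\ \text{ for }0\leq t'\leq T_0.
\]
\begin{enumerate}
\item In case \textup{(T)} we have $I_*=[0,T_0]$.
\item In case \textup{(S)}, suppose that $f$ is the Penrose transform of data for which \eqref{equ:ivp} has a solution $\bar u\in L^8_{loc}([0,\infty)\times\bR^3)$. Then $\bar u\in L^5_tL^{10}_x([0,\infty)\times\bR^3)$.
\end{enumerate}
\end{theorem}

If one writes $u=F+v$ with $F=S(t)f^\omega$, the main term in the energy increment of $v$ is $\iint av^5\partial_tF$, after the integration by parts of \cite{OP}. Bounding it by the energy costs half a derivative on $F$. One expects cancellation in this integral, but $v$ depends on $F$ in an unknown way.

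Our idea is to count the functions $v$ that can occur. A single mode of $F$ at frequency $N$ carries energy $\lesssim N^{-1-2s}$. Suppose that $v$ is essentially one of $e^n$ fixed functions. By Gaussian concentration, a modification of $F$ of energy about $nN^{-1-2s}$ then makes it behave as if it were independent of $v$. The functions that we count are the following.

Let $\Pi_L$ be the space-time Littlewood-Paley projections of Section~\ref{sec:prelim}. For $E\geq1$ put
\[
\|h\|_{Z_L}=\inf_{h=h_1+h_2}\Bigl(E^{-1/2}\|h_1\|_{L^1_tL^2_x}+LE^{-1}\|h_2\|_{L^1_{t,x}}\Bigr),
\]
and define
\[
\cE_v(t)=\int_{\bM}\frac12\bigl(|\nabla_{t,x}v|^2+v^2\bigr)+\frac16av^6\,dx+\frac16\int_0^t\!\!\int_{\bM}|\partial_ta|\,v^6\,dx\,dt'.
\]

\begin{definition}
Let $u$ solve \eqref{equ:compact} on $[0,T]$. A function $v$ with $v[\cdot]\in C([0,T];\cH^1)$ and $\cL v\in L^1_tL^2_x$ is an \emph{$E$-remainder} of $u$ if, with $G=u-v$,
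\begin{itemize}
\item[(A1)] $|S(t'-t)G[t]|\leq1$ for $t\in[0,T]$ and $t'\in[0,T_0]$;
\item[(A2)] $\cE_v(t)\leq E$ for $t\in[0,T]$;
\item[(A3)] $\bigl\|\Pi_L\bigl(\one_{[0,T]}(\cL v+av^5)\bigr)\bigr\|_{Z_L}\leq1$ for all dyadic $L\geq1$.
\end{itemize}
We continue $v$ as a free wave for $t<0$ and $t>T$, and cut it off smoothly so that it is supported in $-1\leq t\leq T+1$.
\end{definition}

The next theorem is deterministic. It applies at once to the $E$-remainders of all solutions on all intervals $[0,T]\subset[0,T_0]$.

\begin{theorem}\label{thm:entropy}
Let $\eps>0$, let $R$ be a sufficiently large dyadic number, and let $1\leq E\leq R^3$. The $E$-remainders can be divided into at most $\exp(C_\eps R^{1+\eps}E)$ classes with the following properties. The end times $T$ of the members of a class lie in one interval $[T',T'+R^{-10})$. Any two members satisfy
\begin{equation}\label{equ:close}
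\|\Pi_L(v-v_*)\|_{L^\infty_{t,x}}\leq b(L):=R^{1/2}(L/R)^3+(L/R)^{1/2},\qquad1\leq L\leq R.
\end{equation}
\end{theorem}

We apply this with $R$ slightly smaller than $N^{1+2s}$, separately for each frequency $N$ of the data. This yields the energy bound.

\begin{theorem}\label{thm:energy}
Let $\frac2{17}<s<1$ and let $f^\omega$ be Gaussian data of order $s$ on $\bM$. Almost surely, $S(t)f^\omega$ is bounded on $[0,T_0]\times\bM$, and there is $E<\infty$ such that the solution with data $f^\omega$ has an $E$-remainder on $[0,T]$ for every $T\in I_*$.
\end{theorem}

These results lead to our main theorem.

\begin{theorem}\label{thm:main}
Let $\frac2{17}<s<1$ and let $f^\omega$ be Gaussian data of order $s$ on $\bR^3$ or on $\bR^3/\lambda\bZ^3$. Almost surely, the defocusing quintic wave equation has a global solution $u$ with $u[0]=f^\omega$. It is unique among solutions that lie locally in $L^5_tL^{10}_x$.

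If the data are localized on $\bR^3$, then almost surely $u\in L^5_tL^{10}_x(\bR\times\bR^3)$,
\[
\bigl(u-S(t)f^\omega\bigr)[\cdot]\in C\bigl(\bR;\dot H^1_x(\bR^3)\times L^2_x(\bR^3)\bigr),
\]
and there are finite energy free waves $v^\pm$ such that
\[
\lim_{t\to\pm\infty}\bigl\|\nabla_{t,x}\bigl(u(t)-S(t)f^\omega-v^\pm(t)\bigr)\bigr\|_{L^2_x(\bR^3)}=0.
\]
\end{theorem}

\begin{remark}
The local theory holds for all $s>0$, and we expect Theorem~\ref{thm:main} to hold in that range as well. Our argument does not reach it. The origin of $\frac2{17}$ is explained in Remark~\ref{rem:exponent}. Condition \eqref{equ:CM} limits the energy that any single mode can carry. It therefore does not cover the randomization of an arbitrary element of $\cH^s$, which \cite{OP,OP2} do cover for $s>\frac12$.
\end{remark}

\begin{remark}
In the proof of Theorem~\ref{thm:energy} the rough part evolves in a potential. Adapted linear evolutions of this kind go back to Bourgain \cite{B97}, Bringmann \cite{BrD} and Deng-Nahmod-Yue \cite{DNY}. In \cite{BrD,DNY} the potential is built from lower frequencies of the data, and so it is independent of the wave on which it acts. Ours is selected from a finite deterministic list. The counting argument in Lemma~\ref{lem:linear} is modeled on Novikoff's analysis of the perceptron \cite{Nov}, and is related to the entropy bounds of Maurey and Carl \cite{Carl}.
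\end{remark}

\subsection*{Notation}
Implicit constants may depend on $\bM$, $T_0$, $s$, $\eps$ and the constant in \eqref{equ:CM}. They never depend on $E$ or on dyadic parameters. We write $\partial=\nabla_{t,x}$, and $\|\cdot\|_p$ is the space-time $L^p$ norm. In norms that are $L^1$ in time we also allow finite measures in time.

\section{Deterministic preliminaries}\label{sec:prelim}

\subsection{Harmonic analysis}

Fix an even $\varphi\in C_c^\infty((-2,2))$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[-1,1]$. For dyadic $N,L$ let
\begin{gather*}
P_{\leq N}=\varphi(|\nabla|/N),\qquad P_N=P_{\leq N}-P_{\leq N/2},\qquad\widetilde P_N=P_{\leq4N}-P_{\leq N/8},\\
\Pi_{\leq L}=\varphi(D_t/L)P_{\leq L},\qquad\Pi_L=\Pi_{\leq L}-\Pi_{\leq L/2}\ \ (L\geq2),\qquad\Pi_1=\Pi_{\leq1}.
\end{gather*}
Both choices of $\bM$ are compact Lie groups with bi-invariant metrics. These operators are therefore convolutions, and they commute with invariant vector fields. The kernel of a smooth multiplier at frequency $N$ satisfies
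\begin{equation}\label{equ:kernel}
|\nabla^j\mathsf K(x,y)|\lesssim_{j,k}N^{3+j}(1+N\dist(x,y))^{-k};
\end{equation}
this follows from Poisson summation, or see \cite[Section 2]{BGT}. In particular Bernstein's inequalities hold. On both manifolds the frequency of a product is at most the sum of the frequencies of the factors.

Let $X$ be a mixed Lebesgue space and $X'$ the space with the dual exponents. We use the standard consequences of \eqref{equ:kernel}
\begin{align}
\|(1-\Pi_{\leq L})g\|_X&\lesssim_kL^{-k}\|\partial^kg\|_X,\label{equ:high}\\
\|[\Pi_L,W]g\|_1&\lesssim L^{-1}\|\partial W\|_X\|g\|_{X'}.\label{equ:comm}
\end{align}
The same bounds hold for smooth spatial multipliers. For $k=1$ they follow by writing the difference between a function and its translate as an integral of translates of its gradient. Hence, if the gradient is a sum of several terms, each term may be estimated in its own space $X$.

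\subsection{Strichartz estimates}

On subintervals of $[0,T_0]$ we have \cite{Kap}
\begin{equation}\label{equ:strichartz}
\|z[t]\|_{L^\infty_t\cH^1}+\|z\|_{L^4_tL^{12}_x\cap L^5_tL^{10}_x\cap L^8_{t,x}}\lesssim\|z[t_0]\|_{\cH^1}+\|\cL z\|_{L^1_tL^2_x}.
\end{equation}
On $\bR^3$ this holds globally in time with $\dot H^1\times L^2$ in place of $\cH^1$. For zero data we also have $\|z\|_4\lesssim\|\Box z\|_{4/3}$; see \cite{KT}. The last estimate implies that $L^8_{t,x}$ solutions of \eqref{equ:ivp} are unique in backward light cones.

We also need the following consequence of the a priori $L^5_tL^{10}_x$ bound of Bahouri-G\'erard \cite{BG}, finite speed of propagation, and the standard long-time perturbation argument; compare \cite[Section 3]{DLM} and \cite{OP2}.

\begin{proposition}\label{prop:pert}
In case \textup{(T)}, for every $E$ there is $\delta(E)>0$ with the following property. Let $I=[t_0,t_1]$ have length at most one, let $\|\psi\|_{\cH^1}^2\leq2E$, and let $\|F\|_{L^5_tL^{10}_x(I)}\leq\delta(E)$. Then $\cL z+(F+z)^5=0$, $z[t_0]=\psi$, has a solution in $L^5_tL^{10}_x(I)$.
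\end{proposition}

\subsection{The coefficient}

\begin{lemma}\label{lem:a}
The function $a$ is non-negative and Lipschitz, $\partial_ta\leq0$, and $|\partial a|^{3/2}\lesssim a+|\partial_ta|$. For each $t$ and $0<r\leq1$,
\begin{equation}\label{equ:doubling}
a(t,x)\lesssim r^{-3}\int_{B(x,r)}a(t,y)\,dy
\end{equation}
for all $x$ outside at most one exceptional ball of radius $r$.
\end{lemma}

\begin{proof}
Only case (S) needs an argument. Where $\Omega>0$ we have $\partial_ta=-2\Omega\sin t$ and $\sin^2\theta\leq\sin^2t+2\Omega$. Thus $|\nabla a|\lesssim|\partial_ta|+\Omega^{3/2}$, which gives the first assertions.

Put $\theta_0=\pi-t$, so that $\Omega=\cos\theta-\cos\theta_0$. If $\theta_0<r$, then $a$ vanishes outside the ball $\{\theta<r\}$. Let $\theta_0\geq r$. If $\theta(x)\geq r/2$, then $B(x,r)$ contains a ball of radius $r/4$ on which $\theta\leq\theta(x)$. Otherwise $B(x,r)$ contains $\{\theta<r/4\}$, and on this set $\Omega\gtrsim1-\cos\theta_0\geq\Omega(t,x)$.
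\end{proof}

Consequently, if $\cE_v\leq E$ on an interval $[0,T]$, then on this interval
\begin{equation}\label{equ:basic}
\|av^3\|_{L^\infty_tL^2_x}\lesssim E^{1/2},\qquad\|av^4\|_{L^\infty_tL^{3/2}_x}+\|\partial a\,v^4\|_{L^1_tL^{3/2}_x}\lesssim E^{2/3}.
\end{equation}
We also record the energy identity
\begin{equation}\label{equ:energyid}
\cE_v(t)-\cE_v(0)=\int_0^t\!\!\int_\bM\bigl(\cL v+av^5+(1-\kappa)v\bigr)\partial_tv.
\end{equation}

\section{Proof of Theorem \ref{thm:conditional}: Conditional scattering}\label{sec:cond}

We recall the Penrose transform \cite{Chr,dS}. In this section $(\bar t,\bar x)$ are the coordinates on Minkowski space. The formulas
\[
t\pm\theta=2\arctan(\bar t\pm|\bar x|)
\]
identify $\{\bar t\geq0\}$ with $\{\Omega>0\}\subset[0,\pi]\times\bS^3$, and
\[
\Omega=2\langle\bar t+|\bar x|\rangle^{-1}\langle\bar t-|\bar x|\rangle^{-1},\qquad(\partial_{\bar t}^2-\Delta_{\bar x})(\Omega u)=\Omega^3\cL u.
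\]
Thus $\Omega u$ solves \eqref{equ:ivp} if $u$ solves \eqref{equ:compact} in case (S). With $\Omega_0=2\langle\bar x\rangle^{-2}$, the Penrose transform of data $(\bar f_0,\bar f_1)$ on $\bR^3$ is $(\Omega_0^{-1}\bar f_0,\Omega_0^{-2}\bar f_1)$.

\begin{proof}[Proof of Theorem \ref{thm:conditional}]
(1) At any $t_0\in I_*$ we apply Proposition~\ref{prop:pert} with $F=S(t-t_0)\phi$. Since $|F|\leq1$, the solution extends to $\min(t_0+\tau,T_0)$, where $\tau>0$ is independent of $t_0$. Hence $I_*=[0,T_0]$.

(2) By uniqueness in backward cones, $\Omega u=\bar u$ wherever $\Omega>0$ and $t\in I_*$. For $\eta>0$ the set $\{\Omega\geq\eta\}$ is compact in Minkowski space. So $u\one_{\Omega\geq\eta}\in L^8(I_*\times\bS^3)$.

Suppose that $I_*=[0,T_+)$. Let $X$ be the norm of $u$ in $L^8_{t,x}\cap L^4_tL^{12}_x$ on $[t_0,t_1]\subset I_*$. We have $\|au^5\|_{L^1_tL^2_x}\leq\|\Omega_+u\|_8^2\|u\|_{L^4_tL^{12}_x}^3$. The hypothesis at time $t_0$ and \eqref{equ:strichartz} therefore give
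\[
X\leq C_E+C\bigl(\|u\one_{\Omega\geq\eta}\|_{L^8([t_0,T_+)\times\bS^3)}^2+\eta^2X^2\bigr)X^3.
\]
Choose $\eta$ small in terms of $E$, and then $t_0$ close to $T_+$. By continuity, $X\leq2C_E$ for all $t_1<T_+$. Then $au^5\in L^1_tL^2_x(I_*)$ and $u\in L^5_tL^{10}_x(I_*)$, which is impossible. Thus $I_*=[0,\pi]$.

By Duhamel's formula,
\[
u-S(t)f=\int_0^\pi\one_{t>t'}\,z_{t'}\,dt',\qquad\cL z_{t'}=0,\qquad\int_0^\pi\|z_{t'}[0]\|_{\cH^1}\,dt'<\infty.
\]
The volume element of $\bS^3$ is $\Omega_0^3\,d\bar x$, and $|\nabla_{\bar x}\Omega_0|\lesssim\Omega_0^{3/2}$. So $\Omega z_{t'}$ is a free wave on $\bR^3$ with data of size $\lesssim\|z_{t'}[0]\|_{\cH^1}$ in $\dot H^1\times L^2$. The global Strichartz estimate and Minkowski's inequality give $\bar u-\Omega S(t)f\in L^5_{\bar t}L^{10}_{\bar x}$. Finally, $|\Omega S(t)f|\lesssim\Omega$ and $\|\Omega\|_{L^{10}_{\bar x}}\lesssim\langle\bar t\rangle^{-4/5}\in L^5_{\bar t}$.
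\end{proof}

\section{Proof of Theorem \ref{thm:entropy}: Entropy bounds}

\subsection{Truncation of the nonlinearity}

For dyadic $L$, an \emph{$L$-cell} is a set
\[
Q=[t_Q,t_Q+L^{-1})\times B(x_Q,L^{-1}),
\]
where $t_Q\in L^{-1}\bZ\cap[0,T]$ and $x_Q$ lies in a fixed maximal $L^{-1}$-separated subset of $\bM$. Given an $E$-remainder $v$, let $c_Q$ be the mean of $v(t_Q)$ over $B(x_Q,L^{-1})$, and let
\[
e(Q)=\int_{B(x_Q,5/L)}\bigl(|\partial v|^2+v^2+av^6+1\bigr)(t_Q,x)\,dx.
\]
We add $1$ to $e(Q)$ if $B(x_Q,5/L)$ meets the exceptional ball in \eqref{equ:doubling} for $t=t_Q$ and $r=1/L$. Summing over the $L$-cells gives
\begin{equation}\label{equ:sumcells}
\sum_Qe(Q)\lesssim LE.
\end{equation}

\begin{lemma}\label{lem:cell}
There is $\eta>0$ with the following property. Let $e(Q)\leq\eta$, and let $Q^*=[t_Q,\min(t_Q+L^{-1},T)]\times B(x_Q,3/L)$. Then there is a function $z_Q$ such that on $Q^*$
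\[
|v-c_Q-z_Q|\leq2,\qquad\|z_Q\|_{L^8_{t,x}\cap L^\infty_tL^6_x}\lesssim e(Q)^{1/2},\qquad a(1+|c_Q|)^3\lesssim L^{3/2}e(Q)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $e=e(Q)$ and $c=c_Q$. Since $e\gtrsim L^{-3}$, the number $L$ is large. By the Poincar\'e and Sobolev inequalities on $B(x_Q,5/L)$,
\[
L\|v(t_Q)-c\|_{L^2_x}+\|v(t_Q)-c\|_{L^6_x}\lesssim e^{1/2}.
\]
Let $a_*$ be the supremum of $a(t_Q)$ on $B(x_Q,4/L)$. It bounds $a$ on this ball at all later times. By \eqref{equ:doubling},
\[
a_*(1+|c|)^6\lesssim L^3\int_{B(x_Q,5/L)}a\bigl(1+v^6+(v-c)^6\bigr)(t_Q)\,dx\lesssim L^3e.
\]
This gives the third bound.

Let $G_0=S(t-t_Q)G[t_Q]$ and $z_Q=u-G_0-c$. The first bound follows from (A1). We have $\cL z_Q=-\kappa c-a(c+G_0+z_Q)^5$. On $B(x_Q,4/L)$ the data $z_Q[t_Q]$ agree with data of size $O(e^{1/2})$ in $\cH^1$. Apply \eqref{equ:strichartz} in the truncated cone of height at most $1/L$ over this ball. The constant $1$ has $L^1_tL^2_x$ norm $O(L^{-5/2})$ there. So the space-time norms $X$ of $z_Q$ on the cone satisfy $X\lesssim e^{1/2}+e^{5/6}+X^5$. A continuity argument in $L^5_tL^{10}_x$ finishes the proof.
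\end{proof}

For $\Gamma>0$ define $n_\Gamma(a,y)$ by
\[
\partial_y^2n_\Gamma=\operatorname{sgn}(y)\min(20a|y|^3,\Gamma),\qquad n_\Gamma(a,0)=\partial_yn_\Gamma(a,0)=0,
\]
and put $q_\Gamma(a,y)=ay^5-n_\Gamma(a,y)$. Then $0\leq\partial_yn_\Gamma\leq5ay^4$ and $|\partial_a\partial_yn_\Gamma|\leq5y^4$. The function $q_\Gamma$ vanishes unless $20a|y|^3>\Gamma$, and $|q_\Gamma|\leq a|y|^5$. Hence
\begin{equation}\label{equ:q}
|q_\Gamma|\lesssim\Gamma^{-1}y^8,\qquad|\partial_yq_\Gamma|\lesssim\Gamma^{-2/3}ay^6.
\end{equation}
Consider a point of a cell with $e(Q)\leq\eta$ at which $a(1+|c_Q|)^3\ll\Gamma$. If $q_\Gamma(a,v)\neq0$ there, then $|v|\leq2|z_Q|$. At all such points we therefore have
\begin{equation}\label{equ:qz}
|q_\Gamma(a,v)|\lesssim\Gamma^{-1}|z_Q|^8.
\end{equation}

The next lemma linearizes the truncated nonlinearity. We use repeatedly that $b(L)/L^{1/2}$ is increasing and $b(L)/L^3$ is decreasing.

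\begin{lemma}\label{lem:nonlinear}
Let $v,v_*$ be $E$-remainders on intervals containing $[0,T']$. Put
\[
a'=a\one_{[0,T']},\qquad w=v-v_*,\qquad V=5a'v_*^4.
\]
Let $L\leq M\leq R$, and suppose that $\|\Pi_{L'}w\|_\infty\leq\lambda b(L')$ for all $L'\leq M$. Then
\begin{multline*}
\bigl\|\Pi_L\bigl(n_\Gamma(a',v)-n_\Gamma(a',v_*)\bigr)-V\Pi_Lw\bigr\|_1\\
\lesssim E\Bigl(\lambda b(L)\bigl(M^2L^{-3}+\Gamma^{-2/3}\bigr)+\Gamma M^{-2}+E^{1/6}M^{-3/2}\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
The difference of the nonlinearities is $Ww$, where $W=\int_0^1\partial_yn_\Gamma(a',v_*+\tau w)\,d\tau$. So we must estimate
\[
(W-V)\Pi_Lw+\sum_{L'}[\Pi_L,W]\Pi_{L'}w.
\]
The energy bound and \eqref{equ:high} give
\begin{equation}\label{equ:w}
\begin{gathered}
\|\Pi_{L'}w\|_2+\|(1-\Pi_{\leq L'})w\|_2\lesssim E^{1/2}/L',\\
\|\Pi_{L'}w\|_{L^\infty_tL^3_x}\lesssim(E/L')^{1/2}.
\end{gathered}
\end{equation}
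Let $\alpha=\min(\Gamma,a'|v|^3+a'|v_*|^3)$, so that $\|\alpha\|_2\lesssim E^{1/2}$. By \eqref{equ:q},
\[
|W-V|\lesssim\alpha|w|+\Gamma^{-2/3}a'v_*^6.
\]
Moreover $|w||\Pi_Lw|\lesssim\lambda b(L)\bigl(|\Pi_Lw|+|(1-\Pi_{\leq L})w|\bigr)$. Therefore
\[
\|(W-V)\Pi_Lw\|_1\lesssim E\lambda b(L)\bigl(L^{-1}+\Gamma^{-2/3}\bigr).
\]

Next write $\partial W=W_1+W_2$. In $W_1$ the derivative falls on $v$ or $v_*$, so $|W_1|\lesssim\alpha(|\partial v|+|\partial v_*|)$. In $W_2$ it falls on $a'$, and this includes the jumps at $t=0$ and $t=T'$. By \eqref{equ:basic},
\[
\|W_1\|_1\lesssim E,\qquad\|W_1\|_2\lesssim\Gamma E^{1/2},\qquad\|W_2\|_{L^1_tL^{3/2}_x}\lesssim E^{2/3}.
\]
For $L'<16L$ we use \eqref{equ:comm}. For $L'\geq16L$ the commutator term equals $\Pi_L\bigl((1-\Pi_{\leq L'/16})W\cdot\Pi_{L'}w\bigr)$, and we use \eqref{equ:high}. In both cases
\[
\|[\Pi_L,W]\Pi_{L'}w\|_1\lesssim\frac{1}{\max(L,L')}\min\Bigl(E\|\Pi_{L'}w\|_\infty,\ \frac{\Gamma E}{L'}+\frac{E^{7/6}}{(L')^{1/2}}\Bigr).
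\]
Sum the first bound over $L'\leq M$ and the second over $L'>M$.
\end{proof}

\subsection{A linear counting lemma}

Let $J=[-R,T_0+R]$, and recall that $E\leq R^3$.

\begin{lemma}\label{lem:linear}
Let $L\leq R$ and $(L/R)^{1/2}\lesssim\beta\lesssim R^{10}$. Fix $V\geq0$ with $\|V\|_{L^\infty_tL^{3/2}_x}+\|\partial_tV\|_1\lesssim E$. Consider all real functions $y$ of spatial frequency at most $2L$ such that on $J\times\bM$
\begin{gather*}
(\partial_t^2+1-\Delta+V)y=h_1+h_2,\qquad\|h_1+h_2\|_{L^\infty_tL^1_x}\lesssim R^{10},\\
\|y[-R]\|_{\cH^1}+\|h_1\|_{L^1_tL^2_x}\lesssim E^{1/2},\qquad\|h_2\|_1\lesssim RE\beta L^{-2}.
\end{gather*}
This set is covered by $\exp(CRE\log R)$ balls of radius $\beta$ in $L^\infty(J\times\bM)$.
\end{lemma}

\begin{proof}
Let $P=P_{\leq2L}$, so that $Py=y$. We work in the finite-dimensional space of functions of frequency at most $4L$, and take $V$ right-continuous in time. We construct an approximation $y'$ to $y$. It starts from $y'[-R]=0$ and solves
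\[
(\partial_t^2+1-\Delta+PVP)y'=0,
\]
except for finitely many corrections of its Cauchy data. Put $X=y-y'$ and
\[
\mathcal Q_t(X[t])=\|\partial_tX\|_{L^2_x}^2+\|X\|_{H^1_x}^2+\int_\bM V(PX)^2\,dx.
\]
By Bernstein's inequality, the functionals
\[
(X_0,X_1)\mapsto PX_0(x),\qquad(X_0,X_1)\mapsto L^{-1}PX_1(x)
\]
have squared dual norm at most $C_0L$ with respect to $\mathcal Q_t$.

Fix a grid in $J\times\bM$ of mesh $R^{-C_1}$ that includes the time $-R$, where $C_1$ is large. Suppose that at a grid time $t$ one of these functionals $\ell$, with $x$ in the grid, satisfies $|\ell(X[t])|>\beta/4$. Let $\ell^*$ be the vector representing $\ell$ in the inner product $\mathcal Q_t$. We add
\[
\operatorname{sgn}\bigl(\ell(X[t])\bigr)\frac{\beta}{4C_0L}\,\ell^*
\]
to $y'[t]$. Expanding the square shows that this lowers $\mathcal Q_t(X[t])$ by at least $\beta^2/(16C_0L)$. We repeat this until no such functional remains, and then evolve to the next grid time.

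As long as $\mathcal Q_t(X[t])\leq R^{100}$, the equation and Bernstein's inequality bound the derivatives of $PX$ and $P\partial_tX$ by a fixed power of $R$. If $C_1$ is large, it follows that between corrections
\[
|PX|\leq\beta,\qquad|P\partial_tX|\leq L\beta.
\]
Between corrections we also have
\[
\frac d{dt}\mathcal Q_t(X[t])=2\int(h_1+h_2)P\partial_tX\,dx+\int\partial_tV\,(PX)^2\,dx.
\]
So the initial value of $\mathcal Q_t(X[t])$ plus its total increase is
\[
\lesssim E+E^{1/2}\sup_t\mathcal Q_t(X[t])^{1/2}+RE\beta^2L^{-1}+E\beta^2,
\]
and hence it is $O(RE\beta^2/L)$. This is much smaller than $R^{100}$, so the bounds hold on all of $J$. It also shows that there are $O(RE)$ corrections.

The function $y'$ is determined by the list of corrections, and each correction is one of $R^{C}$ possibilities. Since $|y-Py'|\leq\beta$, the lemma follows.
\end{proof}

\subsection{Conclusion}

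\begin{proof}[Proof of Theorem \ref{thm:entropy}]
\emph{Step 1: the large values.} First group the remainders by the value $T'$ obtained by rounding $T$ down to $R^{-10}\bZ$. For $L\leq R$ let $\cB_L$ be the union of the $L$-cells with $t_Q\leq T'$ and $e(Q)>\eta L/R$. By \eqref{equ:sumcells} there are $O(RE)$ such cells among $O(L^4)$. So we can arrange that all the sets $\cB_L$ are constant on each class, using $\exp(CRE\log^2R)$ classes.

Let $\Gamma_L=CL^2R^{-1/2}$ with $C$ large, and let $q=q_{\Gamma_L}(a',v)$. By Lemma~\ref{lem:cell}, the bound \eqref{equ:qz} applies outside $\cB_L$. Hence
\[
\|q\one_{\cB_L^c}\|_1\lesssim\Gamma_L^{-1}(L/R)^3LE\lesssim ELR^{-3/2}.
\]

To treat $q\one_{\cB_L}$, cut $\cB_L$ into $O(R^{1+4\eps}E)$ pieces of diameter $R^{-\eps}/L$. On each piece, expand the kernel of $\Pi_L$ in the integration variable to order $\lceil10/\eps\rceil$. Recall that $\|q\|_1\lesssim E$. Up to an $L^1$ error $O(R^{-10}E)$, the function $\Pi_L(q\one_{\cB_L})$ is then a combination of $O(R^{1+4\eps}E)$ fixed functions of bounded $L^1$ norm, with coefficients $O(E)$. We round these coefficients to multiples of $R^{-20}$ and refine the classes accordingly.

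This gives $\exp(CR^{1+5\eps}E)$ classes, in each of which
\begin{equation}\label{equ:step1}
\bigl\|\Pi_L\bigl(q_{\Gamma_L}(a',v)-q_{\Gamma_L}(a',v_*)\bigr)\bigr\|_1\lesssim ELR^{-3/2}\leq RE\,b(L)L^{-2},\qquad L\leq R.
\end{equation}

\emph{Step 2: halving the diameter.} By Bernstein's inequality, \eqref{equ:close} holds with $\lambda b(L)$ in place of $b(L)$ for some dyadic $\lambda\lesssim R^2$. Suppose it holds on a class with some $\lambda\geq2$. We split this class into $\exp(CRE\log^2R)$ classes on which it holds with $\lambda/2$. After $O(\log R)$ such steps the theorem follows, with $\eps$ renamed.

Fix $v_*$ in the class and use the notation of Lemma~\ref{lem:nonlinear}. By \eqref{equ:basic}, the potential $V$ satisfies the hypotheses of Lemma~\ref{lem:linear}. Every member of the class satisfies
\[
\bigl\|\Pi_L\bigl((\partial_t^2+1-\Delta)v+a'v^5\bigr)\bigr\|_{Z_L}\lesssim1,\qquad L\leq R.
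\]
Indeed, this is (A3) up to two errors. The time cutoff and the mass term contribute $O(E^{1/2})$ in $L^1_tL^2_x$. The interval $[T',T]$ contributes $O(R^{-10}E)$ in $L^1_{t,x}$.

Apply Lemma~\ref{lem:nonlinear} with $\Gamma=\Gamma_L$ and $M\sim(LR)^{1/2}$. We have
\begin{gather*}
M^2L^{-3}+\Gamma_L^{-2/3}\lesssim RL^{-2},\\
\Gamma_LM^{-2}+E^{1/6}M^{-3/2}\lesssim LR^{-3/2}+R^{1/2}L^{-3/2}=R\,b(L)L^{-2}.
\end{gather*}
Together with \eqref{equ:step1}, this gives
\[
\|\Pi_L(a'v^5-a'v_*^5)-V\Pi_Lw\|_1\lesssim RE\lambda b(L)L^{-2}.
\]
Also $E/L\leq RE\,b(L)L^{-2}$. So $y=\Pi_Lw$ satisfies the hypotheses of Lemma~\ref{lem:linear} with $\beta=\lambda b(L)/4$. The crude $L^\infty_tL^1_x$ bound follows by estimating the left side of the equation for $y$ directly. For $t\notin J$ we have $|y|\leq R^{-10}$, by the decay of the kernel of $\Pi_L$.

The common refinement of the resulting covers, over all $L\leq R$, is the required splitting.
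\end{proof}

\section{Proof of Theorem \ref{thm:energy}: Energy bounds}

Let $\sigma=\frac2{17}$ and $\eps=(s-\sigma)/100$. Let $K$ be a large dyadic number and $E=K^3$. For dyadic $N>K$ choose dyadic numbers $R,L_0,M$ and an amplitude $\rho=\rho_N$ by
\[
R\sim N^{21/17}=N^{1+2\sigma},\qquad L_0\sim N^{15/17},\qquad M\sim N^{75/68},\qquad\rho=N^{-\sigma-\eps}.
\]
Then $L_0\ll N\ll M\ll R$, $N^3L_0^{-2}\sim R$, and $b(N)\sim N^{-3/34}$.

\subsection{The classes at frequency $N$}

Take the classes of Theorem~\ref{thm:entropy} for this $R$. For $L_0\leq L\leq N$, call an $L$-cell with $t_Q\leq T'$ \emph{bad} if $e(Q)>\eta(L_0/L)^2$. By \eqref{equ:sumcells},
\begin{equation}\label{equ:badcount}
\#\{\text{bad $L$-cells}\}\lesssim L^3L_0^{-2}E\lesssim RE.
\end{equation}
Refine the classes so that the bad cells are the same for all members of a class. There are still at most $\exp(CR^{1+\eps}E)$ classes.

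For each class $\cC$ fix a representative $v_*$, and let $\cB$ be the union of the bad cells intersected with $\{t\leq T'\}$. All these choices are deterministic. Put
\[
V=5a'v_*^4,\qquad V_N=\Pi_{\leq N}\min(V,N^2).
\]
We have $\|\partial V\|_1\lesssim E$ by \eqref{equ:basic}, and $V\one_{V>N^2}\leq V^{3/2}/N$. So for all $j\geq0$
\begin{equation}\label{equ:VN}
\begin{gathered}
\|V-V_N\|_1\lesssim E/N,\qquad\|\partial^{j+1}V_N\|_1\lesssim N^jE,\qquad\|\partial^jV_N\|_\infty\lesssim N^{j+2},\\
\|\partial^jV_N\|_{L^\infty_tL^{3/2}_x}\lesssim N^jE^{2/3},\qquad\|\partial^jV_N\|_{L^\infty_tL^2_x}\lesssim N^{j}(NE)^{1/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:force}
Let $v\in\cC$ and $w=v-v_*$. Then $a'v^5-a'v_*^5-V_Nw=\Phi+\Phi_{\cB}$, where $\Phi_\cB$ is supported in $\cB$, $\|\Phi_\cB\|_1\lesssim E$, $\|\Phi\|_1\lesssim E^2$, and
\[
\|\Pi_L\Phi\|_1\lesssim EN^{\sigma-1}(L/N)^3\qquad\text{for }N/4\leq L\leq M.
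\]
\end{lemma}

\begin{proof}
Let $\Gamma=CL_0^{3/2}$ with $C$ large, and let $\Phi_\cB=\bigl(q_\Gamma(a',v)-q_\Gamma(a',v_*)\bigr)\one_\cB$. The two crude bounds follow from (A2).

Let $(t,x)\notin\cB$ with $0\leq t\leq T'$. For $L_0\leq L\leq N$ choose an $L$-cell $Q_L$ containing $(t,x)$. None of these cells is bad. The number $c_{Q_{2L}}$ is an average of $v$ over a ball of radius $1/(2L)$ in a time slice of $Q_L^*$. So Lemma~\ref{lem:cell} gives
\[
|c_{Q_{2L}}-c_{Q_L}|\lesssim1+(Le(Q_L))^{1/2}\lesssim1+L_0L^{-1/2}.
\]
Summing over $L$ and applying Lemma~\ref{lem:cell} to $Q_{L_0}$, we get $a(t,x)(1+|c_{Q_N}|)^3\lesssim L_0^{3/2}$. Thus \eqref{equ:qz} holds at $(t,x)$ with $Q=Q_N$, and
\[
\|q_\Gamma(a',v)\one_{\cB^c}\|_1\lesssim\Gamma^{-1}(L_0/N)^6NE\sim N^{-35/34}E.
\]
The same bound holds for $v_*$.

For the truncated part we apply Lemma~\ref{lem:nonlinear} with $\lambda=1$. Note that
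\[
b(N)M^2N^{-3}\sim\Gamma M^{-2}\sim\Gamma^{-2/3}\sim N^{\sigma-1},\qquad E^{1/6}M^{-3/2}\leq N^{-1}.
\]
It remains to replace $V\Pi_Lw$ by $\Pi_L(V_Nw)$. Their difference is
\[
(V-V_N)\Pi_Lw-[\Pi_L,V_N]\Pi_{\leq16L}w.
\]
By \eqref{equ:VN}, \eqref{equ:comm} and \eqref{equ:close}, its $L^1$ norm is $O(Eb(L)/N)$.
\end{proof}

\begin{remark}\label{rem:exponent}
For a general $\sigma\leq\frac18$ one would take $R=N^{1+2\sigma}$ and $L_0=N^{1-\sigma}$, so that $b(N)\sim N^{1/2-5\sigma}$. We need both $b(N)M^2N^{-3}$ and $L_0^{3/2}M^{-2}$ to be $O(N^{\sigma-1})$. Their product is $N^{-1-13\sigma/2}$, which forces $\sigma\geq\frac2{17}$.
\end{remark}

\subsection{Adapted linear waves}

Let $\Lambda=(\kappa-\Delta)^{1/2}$. Let $X_N\subset L^2(\bM)$ be the space of complex functions with frequencies in $[N/8,8N]$, regarded as a real Hilbert space. Given $\cC$ and $\xi\in X_N$, solve
\[
i\partial_t\Psi=(\Lambda+A)\Psi,\quad\Psi(0)=\xi,\qquad A=\tfrac12BV_NB,\quad B=\Lambda^{-1/2}\widetilde P_N,
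\]
and put $G_N=\re P_N\Psi$. This evolution preserves the $L^2$ norm, and $\partial_tG_N=\im P_N(\Lambda+A)\Psi$.

For integers $3\leq j\leq NT'$ fix $\chi_j\in C_c^\infty((0,j/N))$ with $\chi_j=1$ on $[1/N,(j-1)/N]$ and $|\partial_t^k\chi_j|\lesssim_kN^k$. The energy that $G_N$ transfers to a function $z$ is measured by
\[
\ell_j(z)=\iint\chi_j\bigl(az^5\partial_tG_N-\cL G_N\,\partial_tz\bigr)\,dx\,dt.
\]
Let $\cK(\cC)$ be the set of $\xi\in X_N$ such that
\begin{itemize}
\item[(K1)] $|\Psi(t)|\leq\rho$ and $|S(t'-t)G_N[t]|\leq\rho$ for $t,t'\in[0,T_0]$;
\item[(K2)] $|\partial_tG_N|\leq N^{-10}$ on $\cB$;
\item[(K3)] $\ell_j(v_*)=0$ for all $j$.
\end{itemize}

\begin{lemma}\label{lem:adapted}
Let $\xi\in\cK(\cC)$ and $r_N=\cL G_N+V_NG_N$. On $[0,T_0]\times\bM$ we have, for all $k\geq0$,
\begin{equation}\label{equ:r}
\begin{gathered}
\|\partial^kG_N\|_\infty\lesssim N^k\rho,\qquad\|\partial^kr_N\|_1\lesssim N^{k-1}\rho E,\\
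\|r_N\|_{L^\infty_tL^1_x}\lesssim\rho E,\qquad\|r_N\|_{L^\infty_tL^2_x}\lesssim\rho(NE)^{1/2}.
\end{gathered}
\end{equation}
Moreover $|\ell_j(v)|\lesssim N^{-\eps}E$ for every $v\in\cC$ and every $j$.
\end{lemma}

\begin{proof}
The equation, (K1) and \eqref{equ:VN} give $|\partial^k\Psi|\lesssim N^k\rho$. Differentiating the equation in time gives $\cL\Psi=-(\Lambda A+A\Lambda+A^2+i\partial_tA)\Psi$. Since $P_N\Lambda B^2=P_N$, we obtain
\[
r_N=-\re\Bigl(\tfrac12[P_N\Lambda B,V_N]B\Psi+\tfrac12[P_NB,V_N]B\Lambda\Psi+P_NA^2\Psi+iP_N(\partial_tA)\Psi\Bigr).
\]
In $L^1_{t,x}$, the commutators and the last term are $O(N^{-1}\|\partial V_N\|_1\rho)$, and the third term is $O(N^{-2}\|V_N\|_{L^\infty_tL^2_x}^2\rho)$. Both quantities are $O(\rho E/N)$. Each derivative costs a factor $N$. The fixed-time bounds follow from \eqref{equ:VN} without using the commutator structure. This proves \eqref{equ:r}.

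Integrating by parts in time, we find
\begin{equation}\label{equ:ell}
\ell_j(z)=\iint\gamma\,(az^5-V_Nz)+\iint\zeta z,
\end{equation}
where $\gamma=\chi_j\partial_tG_N$ and $\zeta=\partial_t(\chi_jr_N)-G_N\partial_t(\chi_jV_N)$. These functions satisfy
\begin{equation}\label{equ:gammazeta}
\|\partial^k\gamma\|_\infty\lesssim N^{k+1}\rho,\qquad\|\partial^k\zeta\|_1\lesssim N^k\rho E.
\end{equation}
By (K3) and Lemma~\ref{lem:force},
\[
\ell_j(v)=\ell_j(v)-\ell_j(v_*)=\iint\gamma\Phi_\cB+\iint\gamma\Phi+\iint\zeta w.
\]

The first term is $O(N^{-10}E)$ by (K2). The spatial frequency of $\gamma$ is at least $N/2$. So by \eqref{equ:high}, for $k$ large,
\[
\Bigl|\iint\gamma\Phi\Bigr|\lesssim\sum_{L\geq N/4}N\rho\,(N/L)^k\|\Pi_L\Phi\|_1\lesssim\rho N^\sigma E=N^{-\eps}E.
\]
For $L>M$ we used $\|\Phi\|_1\lesssim N^3E$ and the fact that $M/N$ is a positive power of $N$. In the same way,
\[
\Bigl|\iint\zeta w\Bigr|\lesssim\rho E\sum_L\min\bigl(1,(N/L)^k\bigr)\|\Pi_Lw\|_\infty\lesssim\rho E.
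\]
Here we used \eqref{equ:close} for $L\leq R$, and $\|\Pi_Lw\|_\infty\lesssim(LE)^{1/2}$ for $L>R$.
\end{proof}

\subsection{A large deviation estimate}

For data $f=(f_0,f_1)$ put $\xi_N=\widetilde P_N(f_0+i\Lambda^{-1}f_1)$, so that $P_Nf=(\re P_N\xi_N,\im\Lambda P_N\xi_N)$. For Gaussian data of order $s$, condition \eqref{equ:CM} shows that $\xi_N$ is a centered Gaussian vector in $X_N$ whose covariance operator has norm $O(N^{-3-2s})$.

We use Gaussian concentration \cite{Borell} in the following form. If the covariance has norm at most $\varsigma^2$, then a $1$-Lipschitz function exceeds its median by $\lambda$ with probability at most $\exp(-\lambda^2/2\varsigma^2)$.

\begin{proposition}\label{prop:ld}
If $K$ is large and $N>K$, then with probability at least $1-e^{-NE}$,
\begin{equation}\label{equ:dist}
\dist(\xi_N,\cK(\cC))\leq N^{-1-\eps}E^{1/2}\qquad\text{for every class }\cC.
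\end{equation}
\end{proposition}

\begin{proof}
Fix $\cC$.

\emph{Step 1.} We find a subspace $Y\subset X_N$ of codimension $O(N^{7\eps}RE)$ on which (K3) holds and (K1) implies (K2). Condition (K3) consists of $O(N)$ linear equations for $\xi$.

For each bad $L$-cell $Q$ let $r=N^\eps/L$. We require that all spatial derivatives of $\Psi(t_Q)$ of order at most $D$ vanish on an $N^{-1-\eps}$-net of $B(x_Q,r)$. Here $D$ is a large constant depending on $\eps$. These are $O(N^{3+6\eps}L^{-3})$ linear equations. By \eqref{equ:badcount}, the total number of equations is $O(N^{7\eps}RE)$.

Let $\xi\in Y$ satisfy (K1). Taylor's formula gives $|\Psi(t_Q)|\lesssim N^{-\eps D}$ on $B(x_Q,r)$. We propagate this smallness with the weight
\[
\mu(t,x)=1+N\bigl(r-\dist(x,x_Q)-C_2(t-t_Q)\bigr)_+.
\]
On $X_N$ the generator $\Lambda+A$ agrees with a self-adjoint operator whose kernel is $O_m(N^4(1+N\dist(x,y))^{-m})$ for every $m$. Since $\mu\geq1$ is $N$-Lipschitz in $x$,
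\[
|\mu(x)^{2k}-\mu(y)^{2k}|\lesssim_k(1+N\dist(x,y))^{2k}(\mu(x)\mu(y))^{k-1/2}.
\]
By Schur's test,
\[
\frac d{dt}\int\mu^{2k}|\Psi|^2\leq-2kC_2N\int_{\mu>1}\mu^{2k-1}|\Psi|^2+C_kN\int\mu^{2k-1}|\Psi|^2.
\]
For $C_2\geq C_k$ the right side is at most $C_kN\|\Psi\|_{L^2_x}^2\lesssim N$. If $D\geq k/\eps$, the weighted integral is $O(1)$ at $t=t_Q$.

For $t_Q\leq t\leq t_Q+1/L$ we have $\mu\gtrsim N^\eps$ on $B(x_Q,r/2)$. So the $L^2$ norm of $\Psi(t)$ on this ball is $O(N^{1/2-\eps k})$. Choose $k\geq20/\eps$. The decay of the kernel of $P_N(\Lambda+A)$ then gives (K2) on $Q$.

\emph{Step 2.} Let $\xi'$ be the orthogonal projection of $\xi_N$ to $Y$. Then
\[
\mathbb E\|\xi_N-\xi'\|_{L^2_x}^2\lesssim N^{-3-2s+7\eps}RE\ll N^{-2-2\eps}E.
\]
The covariance of $\xi'$ also has norm $O(N^{-3-2s})$. By conservation of the $L^2$ norm and Bernstein's inequality, each point value in (K1) is a linear functional of $\xi'$ of norm $O(N^{3/2})$. It is therefore Gaussian with variance $O(N^{-2s})$. These values are Lipschitz in $(t,t',x)$ with constant $O(N^{5/2}\|\xi'\|_{L^2_x})$, and $\mathbb E\|\xi'\|_{L^2_x}^2\lesssim N^{-2s}$.

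A union bound over a grid of mesh $N^{-10}$ now shows that $\xi'$ satisfies (K1) with probability at least $\frac9{10}$. In that case $\xi'\in\cK(\cC)$ by Step 1. So the median of $\dist(\xi_N,\cK(\cC))$ is at most $\frac12N^{-1-\eps}E^{1/2}$.

\emph{Step 3.} The distance to $\cK(\cC)$ is $1$-Lipschitz. By concentration, the inequality in \eqref{equ:dist} fails for $\cC$ with probability at most $\exp(-cN^{1+2s-2\eps}E)$. There are at most $\exp(CN^{1+2\sigma+2\eps}E)$ classes, so a union bound finishes the proof.
\end{proof}

\subsection{The bootstrap argument}

The remainder of the argument is deterministic.

\begin{proposition}\label{prop:improve}
Let $f$ satisfy
\begin{equation}\label{equ:data}
\|f\|_{\cH^0}+\sup_{N\geq1}N^\sigma\|P_NS(t)f\|_{L^\infty([0,T_0]\times\bM)}\leq C_f.
\end{equation}
Let $K$ be large in terms of $C_f$, and suppose that \eqref{equ:dist} holds for all $N>K$. If the solution $u$ with data $f$ has an $E$-remainder $v$ on $[0,T]$, then it has an $E$-remainder $\tilde v$ on $[0,T]$ for which \textup{(A2)} holds with $E/2$ and \textup{(A3)} holds with $1/2$ on the right side.
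\end{proposition}

\begin{proof}
Let $\delta=K^{-\eps}$. For each $N>K$, the function $v$ belongs to one of the classes $\cC$ at frequency $N$. Choose $\xi\in\cK(\cC)$ within $N^{-1-\eps}E^{1/2}$ of $\xi_N$, and let $G_N$ be the corresponding adapted wave. Define
\[
\tilde G=\sum_{K<N\leq N_1}G_N+(1-P_{\leq N_1})S(t)f,\qquad\tilde v=u-\tilde G.
\]
Here $N_1$ is so large that
\[
\|(1-P_{\leq N_1})S(t)f\|_\infty\bigl(1+\|u\|_{L^5_tL^{10}_x([0,T])}\bigr)^4\leq1.
\]
No constant below depends on $N_1$. The function $\tilde v$ has the regularity required of a remainder. By (K1) and \eqref{equ:data}, condition (A1) holds for $\tilde G$, even with the bound $\delta$. In particular $d=\tilde v-v$ satisfies $|d|\leq2$.

\emph{Step 1: the initial energy.} By \eqref{equ:VN} we have $\|A(0)\xi\|_{L^2_x}\lesssim\rho(E/N)^{1/2}$. Hence $\|P_Nf-G_N[0]\|_{\cH^1}\lesssim N^{-\eps}E^{1/2}$. Also $\|P_{\leq K}f\|_{\cH^1}\lesssim C_fK$ and $|\tilde v(0)|\lesssim C_f+1$. Since $E=K^3$, we conclude that $\cE_{\tilde v}(0)\lesssim\delta E$.

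Let $T_1\leq T$ be maximal such that $\cE_{\tilde v}\leq E$ on $[0,T_1]$. In Steps 2 and 3 all norms are taken on $[0,T_1]\times\bM$.

\emph{Step 2: the equation.} We have
\[
\cL\tilde v+a\tilde v^5=h_0-\sum_{K<N\leq N_1}h_N,\qquad h_N=5a\tilde v^4G_N+\cL G_N=(5a\tilde v^4-V_N)G_N+r_N,
\]
where
\[
|h_0|\lesssim a|\tilde v|^3\tilde G^2+|\tilde G|^5+\tilde v^4\,|(1-P_{\leq N_1})S(t)f|.
\]
By \eqref{equ:basic} and the choice of $N_1$, we get $\|h_0\|_{L^1_tL^2_x}\lesssim\delta E^{1/2}$.

For $z=v$ and $z=\tilde v$, the function $D_z=5az^4-V_N$ satisfies
\begin{equation}\label{equ:D}
\|D_z\|_{Z_N}\lesssim1,\qquad\|\partial D_z\|_1+\|D_z\|_{L^\infty_tL^1_x}\lesssim E.
\end{equation}
The second bound follows from \eqref{equ:basic} and \eqref{equ:VN}. For the first, let $w=v-v_*$ and note that $|\Pi_{\leq N}w|\lesssim b(N)\lesssim1$. So for $t\leq T'$,
\[
|5az^4-V|\lesssim a\bigl(|z|^3+|v_*|^3\bigr)\bigl(1+|(1-\Pi_{\leq N})w|\bigr).
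\]
By \eqref{equ:w}, this is the sum of a term of size $E^{1/2}$ in $L^1_tL^2_x$ and a term of size $E/N$ in $L^1_{t,x}$. The difference $V-V_N$ and the interval $[T',T]$ each contribute $O(E/N)$ in $L^1_{t,x}$.

\emph{Step 3: the energy increment.} We claim that for $t\leq T_1$,
\begin{equation}\label{equ:increment}
\Bigl|\int_0^t\!\!\int h_N\,\partial_t\tilde v\Bigr|\lesssim N^{-\eps}E.
\end{equation}
Integrating by parts in time gives
\[
-\int_0^t\!\!\int h_N\,\partial_t\tilde v=\int_0^t\!\!\int\bigl(a\tilde v^5\partial_tG_N-\cL G_N\,\partial_t\tilde v\bigr)+O(\rho E).
\]
By \eqref{equ:VN} and \eqref{equ:r}, the spatial integral on the right is $O(N\rho E)$ at each time. This proves the claim for $t\leq5/N$. Otherwise choose $j$ with $t-2/N\leq j/N\leq t-1/N$. Then $3\leq j\leq NT'$, and the right side equals $\ell_j(\tilde v)+O(\rho E)$.

Lemma~\ref{lem:adapted} bounds $\ell_j(v)$. So it suffices to show that $\ell_j(\tilde v)-\ell_j(v)=O(\rho E)$. By \eqref{equ:ell},
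\[
\ell_j(\tilde v)-\ell_j(v)=\iint\zeta d+\iint\gamma\Theta+\iint\gamma D_vd,\qquad\Theta=a(\tilde v^5-v^5-5v^4d).
\]
The first term is $O(\rho E)$ by \eqref{equ:gammazeta}, since $|d|\leq2$. For the second, note that
\[
|\nabla\Theta|\lesssim(1+|v|^3)\bigl(a|\nabla v|+a|\nabla d|+|\nabla a|\bigr).
\]
Hence $\|\nabla\Theta\|_1\lesssim E$. As $\gamma$ has spatial frequency at least $N/2$ and $|\gamma|\lesssim N\rho$, the second term is $O(\rho E)$.

In the third term write $d=d_1+d_2$ with $d_1=P_{\leq N/16}d$. The function $\gamma d_1$ is $O(N\rho)$ and has spatial frequency at least $N/4$. So its contribution is $O(\rho\|\nabla D_v\|_1)=O(\rho E)$. Finally, $d_2$ is bounded and $\|d_2\|_{L^\infty_tL^2_x}\lesssim E^{1/2}/N$. The $Z_N$ bound in \eqref{equ:D} then gives $\|D_vd_2\|_1\lesssim E/N$. This proves \eqref{equ:increment}.

We sum \eqref{equ:increment} over $N$ and use \eqref{equ:energyid}. This gives
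\[
\cE_{\tilde v}(t)\lesssim\delta E+\int_0^t\cE_{\tilde v}(t')\,dt'.
\]
By Gronwall's inequality, $\cE_{\tilde v}\leq C\delta E\leq E/2$ on $[0,T_1]$. Hence $T_1=T$.

\emph{Step 4: condition \textup{(A3)}.} The term $h_0$ contributes $O(\delta)$. Let $g=\one_{[0,T]}h_N$. For $L\leq N$, the bounds \eqref{equ:D} and \eqref{equ:r} give
\[
\|\Pi_Lg\|_{Z_L}\lesssim\|g\|_{Z_N}\lesssim\rho.
\]
For $L>N$ we use \eqref{equ:high} with $k=1$. The derivative $\partial g$ is the sum of $\one_{[0,T]}D_{\tilde v}\,\partial G_N$ and a measure of mass $O(\rho E)$, which includes the jumps at $t=0$ and $t=T$. Since $\|\cdot\|_{Z_L}\leq(L/N)\|\cdot\|_{Z_N}$, both parts are $O(L\rho)$ in $Z_L$. So again $\|\Pi_Lg\|_{Z_L}\lesssim\rho$. As $\sum_{N>K}\rho_N\lesssim\delta$, condition (A3) holds with $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
The point values of $P_NS(t)f^\omega$ are Gaussian with variance $O(N^{-2s})$. A union bound over a fine grid and the Borel-Cantelli lemma show that \eqref{equ:data} holds almost surely for some $C_f$. In particular $S(t)f^\omega$ is bounded.

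The sum $\sum_K\sum_{N>K}e^{-NK^3}$ is finite. So by Proposition~\ref{prop:ld}, almost surely \eqref{equ:dist} holds for all sufficiently large $K$ and all $N>K$. Fix such a $K$, large enough for Proposition~\ref{prop:improve}, and let $T\in I_*$.

On the trivial interval $\{0\}$, the choice $\tilde v[0]=P_{\leq K}f^\omega$ is a remainder with the improved bounds of Proposition~\ref{prop:improve}. Suppose we have a remainder $\tilde v$ with these bounds on $[0,T_1]$, where $T_1<T$. Continue $\tilde G=u-\tilde v$ past $T_1$ as a free wave, and set $\tilde v=u-\tilde G$ there. This preserves (A1). On $I=[T_1,\min(T_1+\tau,T)]$ we have
\[
\|\cL\tilde v+a\tilde v^5\|_{L^1_tL^2_x(I)}=\|a(\tilde v^5-u^5)\|_{L^1_tL^2_x(I)}\lesssim\|u\|_{L^5_tL^{10}_x(I)}^5+\tau.
\]
This is small for some $\tau>0$ that depends on $u$ and $T$ but not on $T_1$. By \eqref{equ:energyid}, $\tilde v$ is then an $E$-remainder on $[0,T_1]\cup I$. Proposition~\ref{prop:improve} restores the improved bounds on this longer interval. After finitely many steps we reach $T$.
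\end{proof}

\section{Proof of Theorem \ref{thm:main}: Almost sure scattering}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses are invariant under time reversal, so we consider $t\geq0$. On a torus we may assume $\lambda\geq1$ after rescaling. We apply Theorem~\ref{thm:energy} for each integer $T_0$. Conditions (A1) and (A2) are the hypotheses of Theorem~\ref{thm:conditional}(1), so the solution is almost surely global.

On $\bR^3$, multiply the data by a cutoff that equals one on $B(0,n)$, and regard the result as data on a large torus. These are Gaussian data of order $s$. So almost surely we obtain a solution in the cone $\{|x|+t<n\}$ for every integer $n$. By uniqueness in cones, these solutions define a global solution $u$. It lies locally in $L^5_tL^{10}_x$, and by \eqref{equ:strichartz} also in $L^8_{t,x}$. Uniqueness follows from \eqref{equ:strichartz} and finite speed of propagation in the usual way.

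Now let the data be localized. In stereographic coordinates, the invariant vector fields of $\bS^3$ have polynomial coefficients of degree at most two, and the volume element is $8\langle x\rangle^{-6}dx$. So for $j=1,2$ the map
\[
h\mapsto\Omega_0^{-j}\langle x\rangle^{-8}h
\]
is bounded from $H^r(\bR^3)$ to $H^r(\bS^3)$ when $r=0$ and $r=3$. By interpolation it is bounded for $0\leq r\leq3$. Hence the Penrose transform of $f^\omega$ consists of Gaussian data of order $s$ on $\bS^3$.

Theorem~\ref{thm:energy} in case (S) and Theorem~\ref{thm:conditional}(2) now show that almost surely $u\in L^5_tL^{10}_x([0,\infty)\times\bR^3)$. Thus $u^5\in L^1_tL^2_x$. By Duhamel's formula, $(u-S(t)f^\omega)[t]$ is continuous in $\dot H^1\times L^2$, and the scattering statement holds with
\[
v^+(t)=-\int_0^\infty\frac{\sin((t-t')|\nabla|)}{|\nabla|}\,u^5(t')\,dt'.\qedhere
\]
\end{proof}

\end{document}
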